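\documentclass[twoside]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{latexsym}
\newcommand{\mh}{\mathbb}
\newcommand{\mr}{\mathrm}
\newcommand{\mc}{\mathcal}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\begin{center}
\huge Cyclic homology of Hecke algebras of arbitrary Coxeter groups
and their Schwartz completions\\[1cm]
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{minipage}{13cm}
\textbf{Abstract.}
For every Coxeter group of finite rank and all positive parameters, the
Hecke algebra and its $\ell^1$-Schwartz completion have the same periodic
cyclic homology. The Hochschild and cyclic homology of both algebras are
independent of the parameters.
\end{minipage}
\\[1cm]

\noindent
Let $\Lambda$ be a lattice and $\mc S(\Lambda)$ the convolution algebra of
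rapidly decreasing functions on it. There are two ways to see that
\[ HP_*(\mh C[\Lambda]) \to HP_*(\mc S(\Lambda)) \]
is an isomorphism. The first is spectral. By \cite{HKR,Con} the two sides
are the De Rham cohomologies of a complex torus and of its compact form,
which is a deformation retract. The second is geometric. The cyclic complex
splits over the elements of $\Lambda$. The nonzero elements contribute
nothing to $HP_*$, while $0$ contributes the group homology, before and
after completion. Solleveld \cite{Sol1} extended the spectral argument to a
class of noncommutative algebras:

\begin{thm}\label{thm:1}
An affine Hecke algebra with positive parameters has the same periodic
cyclic homology as its Schwartz completion, via the inclusion.
\end{thm}

His proof rests on finiteness over the center \cite{BN}, the Langlands
classification and the Plancherel isomorphism. With representation theory he
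later obtained the analogue for reductive $p$-adic groups \cite{Sol2}, and
computed the Hochschild homology in both settings \cite{Sol3,Sol4}. In the
affine case it does not depend on the parameters.

These tools are not available for other infinite Coxeter groups. There the
closest result that we know concerns degree zero: He and Schremmer \cite{HS}
determined the cocenter of the generic equal parameter Hecke algebra of a
crystallographic Coxeter group. Traces on smooth completions are studied in
\cite{NPRS} for right-angled hyperbolic groups, and completed group algebras
in \cite{JOR,Eng}. We will extend the geometric argument, and this works for
all Coxeter groups.

Let $(W,S)$ be a Coxeter system with $S$ finite. Let $\Omega$ be a finitely
generated abelian group acting on $(W,S)$, and put $G = W \rtimes \Omega$.
We write $l(w\omega) = l(w)$ for the Coxeter length and
$|w\omega| = l(w) + |\omega|$, where $|\omega|$ is a word length on $\Omega$.
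Let $q^{1/2} : S \to \mh C^\times$ take equal values on $G$-conjugate
elements, and put $\eta_s = q(s)^{1/2} - q(s)^{-1/2}$. The Hecke algebra
$\mc H = \mc H(G,q)$ has a basis $\{N_g : g \in G\}$ with
\[ N_x N_y = N_{xy} \;\text{ if }\; l(xy) = l(x) + l(y), \qquad
   N_s^2 = 1 + \eta_s N_s \;\text{ for }\; s \in S . \]
A subset $I \subset S$ is spherical if it generates a finite group $W_I$.
The corresponding subalgebra is $\mc H_I$. We call $q$ \emph{regular} if
$\mc H_I$ is semisimple for all spherical $I$. Every positive $q$ is regular,
since $\mc H_I$ is then a $C^*$-algebra. The Schwartz completion is
\[ \mc S = \mc S(G,q) = \Big\{ \sum\nolimits_g c_g N_g \;:\;
   \sum\nolimits_g |c_g| (1+|g|)^k < \infty \text{ for all } k \Big\} . \]
We will see that it is a Fr\'echet algebra. Its homology is taken with
completed projective tensor products. For $q=1$ it is the Schwartz algebra
$\mc S(G)$ of \cite{Mey}. An extended affine Weyl group has the form
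$W \rtimes \Omega$ and has polynomial growth, so in that case $\mc S$ is the
usual Schwartz algebra. Thus our main theorem contains Theorem \ref{thm:1}.

\begin{thm}\label{thm:2}
Let $(W,S)$ be any Coxeter system of finite rank and let $q$ be regular, for
instance positive. Then the inclusion induces an isomorphism
\[ HP_*(\mc H(G,q)) \to HP_*(\mc S(G,q)) . \]
\end{thm}

It will be derived from a statement about all three cyclic theories.

\begin{thm}\label{thm:3}
For regular $q$ and $E \in \{HH, HC, HP\}$ there is a commutative diagram
\[ \begin{array}{ccc}
E_*(\mc H(G,q)) & \cong & E_*(\mh C[G]) \\
\downarrow & & \downarrow \\
E_*(\mc S(G,q)) & \cong & E_*(\mc S(G))
\end{array} \]
If $g$ has minimal length in its conjugacy class, the isomorphism on $HH_0$
sends the class of $N_g$ to that of $g$.
\end{thm}

Before turning to the proofs we note some consequences. Burghelea \cite{Bur}
computed the contribution of each conjugacy class $[g]$ to the homology of
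$\mh C[G]$. The proof of Theorem \ref{thm:2} shows that the classes of
infinite order do not contribute to $HP_*$. Hence:

\begin{cor}\label{cor:4}
For regular $q$ we have
$HH_n(\mc H) \cong \bigoplus_{[g]} H_n(Z_G(g);\mh C)$ and
\[ HP_i(\mc H) \cong HP_i(\mc S) \cong
   \bigoplus_{[g] \text{ of finite order}} \;\;
   \bigoplus_{n \equiv i \bmod 2} H_n(Z_G(g);\mh C) . \]
If one element $g$ of minimal length is chosen in each conjugacy class, the
$N_g$ form a basis of $\mc H / [\mc H,\mc H]$.
\end{cor}

A linear relation with generic parameters would survive some positive
specialization. So the linear independence in \cite[Theorem A]{HS} also holds
for noncrystallographic groups and for unequal parameters.

Two questions are not settled here. We do not treat nonregular $q$. Nor do we
know whether Theorem \ref{thm:2} remains true when $G$ has exponential growth
and the $\ell^1$-norms are replaced by $\ell^2$-norms. Theorem \ref{thm:3}
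does not carry over, already at the level of continuous traces. Indeed, let
$G$ be the free product of three groups of order two, for which the
$\ell^2$-completion is an algebra \cite{CKL}. For $q=1$ its continuous traces
form a line, because all nontrivial conjugacy classes grow exponentially. For
$q>2$ the square summable character $N_s \mapsto -q^{-1/2}$ is a second
continuous trace.

To prove Theorem \ref{thm:3} we enlarge the cyclic module of $\mc H$ by means
of the algebras $\mc H_I$, in the spirit of the resolution of Opdam and
Solleveld \cite{OS}. The reduced factorizations of minimal length elements
span a subobject that does not depend on $q$. We contract the quotient by
moving points in the Davis complex. The idea of shortening an element by
decreasing its displacement is due to He and Nie \cite{HN}. Marquis \cite{Mar}
extended it to all Coxeter groups, and Li, Nadler and Yun \cite{LNY} applied
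it to affine Hecke categories. We need two further things. One is a polynomial
bound on the process, which we get from Krasnoselskii's midpoint iteration.
The other is a bound on how often the quadratic relation is used.
\\[2mm]

We start from the boundedness theorem of Chen and Hu \cite[Theorem 1.3]{CH},
which was conjectured by Lusztig.

\begin{thm}\label{thm:5}
Consider the Hecke algebra of $(W,S)$ over $\mh Z[t]$, with $\eta_s = t$ for
all $s$. There is a number $\mathbf a \in \mh N$ such that all structure
constants for the basis $\{N_w\}$ have degree at most $\mathbf a$.
\end{thm}

Compute $N_x N_y$ by multiplying with the letters of a reduced word for $y$,
one at a time. Each $N_z N_s$ is $N_{zs}$ or $N_{zs} + \eta_s N_z$. The result
is a sum indexed by certain sets of skipped letters. These sets do not depend
on $q$, and by Theorem \ref{thm:5} they have at most $\mathbf a$ elements. So
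$N_x N_y$ has $\ell^1$-norm $O\big((1+l(y))^{\mathbf a}\big)$, and it involves
only $N_z$ with $|z| \leq |x| + |y|$. Therefore $\mc S$ is a Fr\'echet algebra.

Until the end of the proof of Proposition \ref{prop:12} we set $\Omega$ aside.
We fix a regular $q$ and an automorphism $\theta$ of $(W,S)$ with
$\eta_{\theta(s)} = \eta_s$. Put $\tilde W = W \rtimes \langle\theta\rangle$,
and let $M \subset \mc H(\tilde W,q)$ be the span of the $N_w$ with
$w \in W\theta$. Let $m(w)$ be the minimal length in the $W$-conjugacy class
of $w$. The next result is due to He \cite[\S 3]{He1}; see also the discussion
of partial conjugation in \cite{He2}.

\begin{thm}\label{thm:6}
Let $I$ be spherical, let $\mc O \subset W\theta$ be an orbit for conjugation
by $W_I$, and let $\mc O_{\min}$ be its set of shortest elements.
\begin{itemize}
\item[(a)] Every element of $\mc O$ can be moved into $\mc O_{\min}$ by steps
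$w \mapsto sws$ with $s \in I$ and $l(sws) \leq l(w)$.
\item[(b)] Any two elements of $\mc O_{\min}$ are connected inside
$\mc O_{\min}$ by steps $w \mapsto xwx^{-1}$, where $x \in W_I$ and $l(xw)$ or
$l(wx^{-1})$ equals $l(x) + l(w)$.
\end{itemize}
\end{thm}

The following function will count the uses of the quadratic relation.

\begin{lem}\label{lem:7}
There is a function $\phi : \tilde W \to [0,\mathbf a]$ such that
\begin{itemize}
\item[(a)] $\phi(vu) \leq \phi(uv)$ if $l(uv) = l(u) + l(v)$,
\item[(b)] $\phi(sw) \leq \phi(w) - 1$ if $s \in S$ and $l(sws) = l(w) - 2$.
\end{itemize}
\end{lem}
\emph{Proof.}
We work in the Hecke algebra of $\tilde W$ over $\mh Z[t]$. The nonzero
elements with coefficients in $\mh N[t]$ are closed under sums and products.
For such an element $x$, let $\deg x$ be the largest degree of a coefficient.
By positivity and Theorem \ref{thm:5},
\[ \deg x + \deg y \leq \deg (xy) \leq \deg x + \deg y + \mathbf a . \]
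Hence $\phi(x) = \lim_k \deg(x^k)/k$ exists and lies between $\deg x$ and
$\deg x + \mathbf a$. Clearly $\phi(x+y) \geq \phi(x)$ and
$\phi(tx) = \phi(x) + 1$. From $(xy)^{k+1} = x (yx)^k y$ we get
$\phi(xy) = \phi(yx)$. Put $\phi(w) = \phi(N_w)$.

In (a) we have $N_{uv} = N_u N_v$, while $N_v N_u - N_{vu}$ has coefficients in
$\mh N[t]$. In (b) we have $N_w = N_s N_{sw}$ and
$N_{sw} N_s = N_{sws} + t N_{sw}$. Both claims follow. $\qquad \Box$
\\[2mm]

For a $W_I$-orbit $\mc O$, let $l(\mc O)$ and $\phi(\mc O)$ be the minima of
$l$ and $\phi$ on $\mc O$. We write $[N_w]$ for the class of $N_w$ in
$M_I = M / [\mc H_I, M]$.

\begin{lem}\label{lem:8}
Let $I$ be spherical. The class $e_{\mc O} = [N_w]$ is the same for all
$w \in \mc O_{\min}$, and the $e_{\mc O}$ form a basis of $M_I$. The minimum
$\phi(\mc O)$ is attained on $\mc O_{\min}$. For every $w \in \mc O$,
\begin{equation}\label{eq:1}
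[N_w] = e_{\mc O} + \sum\nolimits_{\mc O'} c_{\mc O'} e_{\mc O'} ,
\end{equation}
where $\mc O' \subset W_I w W_I$, $l(\mc O') < l(w)$ and
$\phi(\mc O') \leq \phi(w) - 1$. The sum $\sum |c_{\mc O'}|$ is bounded
independently of $w$.
\end{lem}
\emph{Proof.}
If $w' = xwx^{-1}$ is a step as in Theorem \ref{thm:6}.b, then
$N_{w'} = N_x N_w N_x^{-1}$ or $N_{w'} = N_{x^{-1}}^{-1} N_w N_{x^{-1}}$. So
$e_{\mc O}$ is well defined.

Consider a step $w \mapsto sws \neq w$ as in Theorem \ref{thm:6}.a. By the
exchange condition $sw$ or $ws$ is shorter than $w$, so
$\phi(sws) \leq \phi(w)$ by Lemma \ref{lem:7}.a. This proves the claim about
$\phi(\mc O)$. Moving $N_s$ from one end of $N_w$ to the other gives
\[ [N_w] = \begin{cases} [N_{sws}] & \text{if } l(sws) = l(w), \\
   [N_{sws}] + \eta_s [N_{sw}] & \text{if } l(sws) = l(w) - 2 . \end{cases} \]
Now \eqref{eq:1} follows by induction on $l(w)$ and Lemma \ref{lem:7}.b. The
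induction stays inside $W_I w W_I$, so its depth is at most $|W_I|^2$. This
bounds the coefficients.

It remains to prove linear independence. Let $\{x_i\}$ and $\{y_i\}$ be dual
bases of the semisimple algebra $\mc H_I$ for its regular trace form. Then
\begin{equation}\label{eq:2}
p(v) = \sum\nolimits_i y_i v x_i
\end{equation}
is an idempotent operator on $M$ with kernel $[\mc H_I,M]$. It preserves the
span of every double coset of $W_I$. Replace $\eta$ by $z\eta$ with
$z \in \mh C$. The algebra $\mc H_I$ stays semisimple for $z$ in a cofinite,
hence connected, set that contains $0$ and $1$. On that set the rank of $p$ on
a double coset is constant, because it equals the trace. At $z=0$ it is the
number of orbits in the double coset. So the spanning vectors $e_{\mc O}$ are
independent. $\qquad \Box$
\\[2mm]

Let $\mc P$ be the poset of spherical subsets of $S$, including $\emptyset$.
For a chain $\sigma = (I^0 \subsetneq \cdots \subsetneq I^k)$ put
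$I(\sigma) = I^0$. A functor $F$ from $\mc P$ to vector spaces has a normalized
chain complex $C_*(\mc P;F) = \bigoplus_\sigma F(I(\sigma))$. We are interested
in
\[ Z = Z(W,\theta,q) = C_*(\mc P;\, I \mapsto M_I) . \]
By Lemma \ref{lem:8} it has a basis $e = e_{\sigma,\mc O}$, where $\mc O$ is a
$W_{I(\sigma)}$-orbit in $W\theta$. We put $l(e) = l(\mc O)$ and
$\phi(e) = \phi(\mc O)$. The index set does not depend on $q$. So one vector
space carries both the differential $\partial$ and the differential
$\partial_1$ that belongs to $q=1$. Let $Z^{\min}$ be spanned by the
$e_{\sigma,\mc O}$ with $l(\mc O) = m(w)$ for $w \in \mc O$.

We call an operator on $Z$ \emph{tame} if it sends every $e$ to a combination
of basis vectors $e'$ with $l(e') \leq l(e)$ and $\phi(e') \leq \phi(e)$, whose
$\ell^1$-norm is bounded by a polynomial in $l(e)$. The tame operators form an
algebra, which contains $\partial_1$. Apply \eqref{eq:1} to an element of
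$\mc O_{\min}$ at which $\phi(\mc O)$ is attained. This shows that
\begin{equation}\label{eq:3}
\Delta = \partial - \partial_1 \text{ is tame, lowers $\phi$ by at least 1,
and vanishes on } Z^{\min} .
\end{equation}
In particular $Z^{\min}$ is a subcomplex. We want to contract $Z/Z^{\min}$ by a
tame operator.
\\[2mm]

For this we use the Davis complex $\Sigma$, see \cite{Dav}. It is the order
complex of the cosets $cW_I$ with $c \in W$ and $I \in \mc P$. Its chambers are
the translates of the compact subcomplex $K = |\mc P|$. The simplex $c\sigma$
lies in $c'K$ exactly when $c' \in cW_{I(\sigma)}$. With Moussong's metric $d$
it is a CAT(0) space, on which $\tilde W$ acts by isometries. We need the
following facts.
\begin{itemize}
\item The fixed point sets of the reflections, called walls, form a locally
finite family. Each wall bounds two closed convex half-spaces.
\item Exactly $l(w)$ walls separate $K$ from $wK$. If all the walls that
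separate $K$ from $uK$ are among them, then $l(w) = l(u) + l(u^{-1}w)$.
\item Given a point $x$ and a chamber $C$, there is a chamber $x \circ C$ that
contains $x$ and lies on the same side as $C$ of every wall through $x$.
\item Two walls cross if each of the four quadrants contains a chamber. By
Niblo and Reeves \cite{NR} there is a bound $D \geq 1$ on the size of a family
of pairwise crossing walls. We let $D$ also bound the number of walls through
a point.
\end{itemize}
Let $g \in W\theta$. For a chamber $C = cK$ put $g_C = c^{-1} g c$, so that
$l(g_C)$ walls separate $C$ from $gC$. For $x \in \Sigma$ define
\[ l_g(x) = \min_{C \ni x} l(g_C), \qquad
   \phi_g(x) = \min_{C \ni x} \phi(g_C) . \]
The sublevel sets of these functions are unions of chambers. The lowest one
for $l_g$ is $\Sigma_g = \{ x : l_g(x) = m(g) \}$.

\begin{lem}\label{lem:9}
If $y$ lies on the geodesic $[x,gx]$, then $l_g(y) \leq l_g(x)$ and
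$\phi_g(y) \leq \phi_g(x)$.
\end{lem}
\emph{Proof.}
Let $C = cK$ contain $x$, and write $y \circ C = cuK$. A wall that separates
$C$ from $y \circ C$ does not contain $y$. So $y$ lies outside the closed
half-space containing $C$, and by convexity so does $gx$. Hence this wall
separates $C$ from $gC$. Thus $g_C = uv$ with $l(uv) = l(u) + l(v)$, and
$g_{y \circ C} = vu$. Now use $l(vu) \leq l(uv)$ and Lemma \ref{lem:7}.a.
$\qquad \Box$
\\[2mm]

Put $L = 2D+1$. We call a point $z$ \emph{straight} for $g$ if every closed
half-space that contains $g^a z$ and $g^b z$, with $0 < b-a \leq L$, also
contains $g^j z$ for $a<j<b$.

\begin{lem}\label{lem:10}
A straight point lies in $\Sigma_g$.
\end{lem}
\emph{Proof.}
Let $\mc M_j$ be the set of walls containing $z, gz, \ldots, g^j z$. Then
$|\mc M_0| \leq D$ and $\mc M_{j+1} = \mc M_j \cap g \mc M_j$. Once two
consecutive terms agree, the sequence is constant. So $\mc M = \mc M_D$ is
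$g$-stable. Choose a chamber $C'$ with $l(g_{C'}) = m(g)$, and put
\[ C = z \circ (gz \circ ( \cdots \circ (g^D z \circ C'))) . \]
No wall of $\mc M$ separates $C$ from $C'$, or $gC$ from $gC'$. For a wall
$\Pi \notin \mc M$, the chamber $g^j C$ lies on the same side as the first of
the points $g^j z, \ldots, g^{j+D} z$ that is not in $\Pi$.

We say that a wall is passed at step $j$ if it separates $g^j C$ from
$g^{j+1} C$. We claim that no wall outside $\mc M$ is passed twice. Otherwise,
let $b$ be the smallest gap between two passages of any such wall. After a
translation, some $\Pi \notin \mc M$ is passed at steps $0$ and $b$. For
$0<i<b$ the wall $g^i \Pi$ is passed at step $i$, and at no other step strictly
between $i-b$ and $i+b$. Hence
\[ C, \quad gC, \quad g^{i+1} C, \quad g^{b+1} C \]
lie in the four different quadrants of $\Pi$ and $g^i \Pi$. So the walls
$\Pi, g\Pi, \ldots, g^{b-1}\Pi$ cross pairwise, and $b \leq D$. The chambers
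$C, gC, g^{b+1}C$ lie on alternating sides of $\Pi$. Therefore there are
$0 \leq j_0 < j_1 < j_2 \leq b+1+D \leq L$ such that the points $g^{j_i} z$ lie
strictly on alternating sides of $\Pi$. This contradicts straightness and
proves the claim.

Let $d'$ count the walls outside $\mc M$ that separate two chambers. It is a
$g$-invariant pseudometric. By the claim,
\[ k \, d'(C,gC) = d'(C,g^k C) \leq 2 d'(C,C') + k \, d'(C',gC') \]
for all $k \geq 1$, so $d'(C,gC) \leq d'(C',gC')$. The walls of $\mc M$
contribute equally to $l(g_C)$ and $l(g_{C'})$. Hence $l(g_C) \leq m(g)$, and
$z \in C$. $\qquad \Box$
\\[2mm]

Write $f(x) = d(x,gx)$, and let $Tx$ be the midpoint of $[x,gx]$. For
$k \in \mh N$ and $0 \leq s \leq 1$, let $T^{k+s} x$ be the point of
$[T^k x, g T^k x]$ at distance $s f(T^k x)/2$ from $T^k x$. By convexity of the
metric every $T^u$, $u \geq 0$, is 1-Lipschitz. It commutes with $g$, so it does
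not increase $f$, and $u \mapsto T^u x$ has speed at most $f(x)/2$. By
Lemma \ref{lem:9}, $T^u$ preserves all sublevel sets of $l_g$ and $\phi_g$.

\begin{lem}\label{lem:11}
For every $\delta > 0$ there is an $\epsilon > 0$, independent of $g$ and $x$,
such that $d(T^u x, \Sigma_g) \leq \delta$ whenever $u \geq f(x)^2/\epsilon^2$.
\end{lem}
\emph{Proof.}
For each $z \in K$ choose $r_z \in (0,\delta]$ such that every wall not
containing $z$ is at distance more than $L^2 r_z$ from $z$. Cover $K$ by
finitely many of the open balls $B(z,r_z)$, and let $\epsilon$ be the smallest
of their radii.

Let $\mu(y)$ be the midpoint of $[g^{-1}y,gy]$. The points $g^{-1}Ty$ and $Ty$
are the midpoints of $[y,g^{-1}y]$ and $[y,gy]$, so
$f(Ty) \leq \frac12 d(g^{-1}y,gy)$. The CAT(0) inequality gives
\[ d(y,\mu(y))^2 \leq f(y)^2 - \tfrac14 d(g^{-1}y,gy)^2
   \leq f(y)^2 - f(Ty)^2 . \]
Summing over $y = x, Tx, T^2x, \ldots$, we find an integer
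$k \leq f(x)^2/\epsilon^2$ such that $y = T^k x$ satisfies
$d(y,\mu(y)) \leq \epsilon$.

By the choice of $\epsilon$ there are $r \in [\epsilon,\delta]$ and a point $z$
with $d(y,z) < r$, such that every wall not containing $z$ is at distance more
than $L^2 r$ from $z$. Since $\mu$ is 1-Lipschitz, $d(z,\mu(z)) \leq 3r$.

Let $\alpha$ be a closed half-space and put $h_j = d(g^j z,\alpha)$. Each $h_j$
is either $0$ or larger than $L^2 r$. The distance to $\alpha$ is convex and
1-Lipschitz, so
\[ h_{j-1} - 2h_j + h_{j+1} \geq -6r . \]
Suppose that $h_a = h_b = 0$ with $0 < b-a \leq L$. The sequence
$h_j - 3r(j-a)(b-j)$ is convex and vanishes at $a$ and $b$. So for $a<j<b$ we
get $h_j \leq \frac34 L^2 r$, and hence $h_j = 0$. Thus $z$ is straight, and
$d(T^k x,\Sigma_g) \leq \delta$ by Lemma \ref{lem:10}. This inequality persists
for $u \geq k$, because $T^{u-k}$ is 1-Lipschitz and preserves $\Sigma_g$.
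$\qquad \Box$

\begin{prop}\label{prop:12}
The complex $(Z/Z^{\min},\partial)$ has a contracting homotopy that is induced
by a tame operator on $Z$.
\end{prop}
\emph{Proof.}
First we treat $\partial_1$. Sending the simplex $c\sigma$ in the summand $g$
to $e_{\sigma,\mc O}$, where $\mc O$ is the orbit of $c^{-1}gc$, we obtain
\begin{equation}\label{eq:4}
\Big( \bigoplus\nolimits_{g \in W\theta} C_*(\Sigma) \Big)_W \cong
(Z,\partial_1) .
\end{equation}
Here $W$ acts by conjugation on $g$ and by translation on $\Sigma$. The numbers
$l(e)$ and $\phi(e)$ are the values of $l_g$ and $\phi_g$ on the open simplex,
and $Z^{\min}$ comes from the subcomplexes $C_*(\Sigma_g)$.

We pass from Lipschitz chains to simplicial chains with Whitney forms
\cite{Whi}. Let $t_v$ be the barycentric coordinate of a vertex $v$, and fix
$0 < \gamma < 1/(1+\dim K)$. Normalize the functions $\max(t_v - \gamma, 0)$ to
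a partition of unity $\{\psi_v\}$. It is Lipschitz and $W$-equivariant. Choose
$\delta > 0$ such that every $\psi_v$ vanishes within distance $2\delta$ of
$\{t_v = 0\}$. For a simplex $\tau = (v_0,\ldots,v_k)$ and a Lipschitz chain
$\xi$ put
\[ \omega_\tau = k! \sum_i (-1)^i \psi_{v_i} \, d\psi_{v_0} \wedge \cdots
   \widehat{d\psi_{v_i}} \cdots \wedge d\psi_{v_k}, \qquad
   J(\xi) = \sum_\tau \Big( \int_\xi \omega_\tau \Big) \tau . \]
By Stokes' theorem $J$ is a $W$-equivariant chain map. It has three further
properties.
\begin{itemize}
\item If $\xi$ lies within distance $\delta$ of a subcomplex $Y$, then
$J(\xi) \in C_*(Y)$. Indeed, near a point at distance at most $\delta$ from
$y \in Y$, only the $\psi_v$ with $t_v(y) \neq 0$ can be nonzero. These $v$ span
a simplex of $Y$.
\item $J$ is the identity on simplicial chains. This holds for vertices. In
general $J(\tau)$ is a multiple of $\tau$ by the first property, and by
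induction it has the same boundary as $\tau$.
\item If $\xi$ is a $\lambda$-Lipschitz map on a fixed $k$-dimensional polytope,
then $\|J(\xi)\|_1 = O(\lambda^k)$. This is because boundedly many $\omega_\tau$
are nonzero near any point.
\end{itemize}
Take $\epsilon$ from Lemma \ref{lem:11} and define
\[ F_g : [0,1] \times \Sigma \to \Sigma, \qquad
   F_g(s,x) = T^{s f(x)^2/\epsilon^2} x . \]
Let $\tau$ be a simplex with $l_g = \lambda$ on its interior. On $\tau$ the
2-Lipschitz function $f$ is $O(1+\lambda)$. So $F_g$ has Lipschitz constant
$O((1+\lambda)^3)$ on $[0,1] \times \tau$, uniformly in $g$ and $\tau$. Put
\[ h_g(\tau) = - J \big( F_g([0,1] \times \tau) \big) . \]
The family $(h_g)$ is $W$-equivariant, so by \eqref{eq:4} it defines an operator
$h$ on $Z$. As $F_g$ preserves the sublevel sets of $l_g$ and $\phi_g$, the
operator $h$ is tame and preserves $Z^{\min}$. The map $F_g(0,\cdot)$ is the
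identity, and $F_g(1,\cdot)$ takes values within distance $\delta$ of
$\Sigma_g$. Therefore $\partial_1 h + h \partial_1 = 1$ on $Z/Z^{\min}$.

For general $q$ we obtain, on $Z/Z^{\min}$,
\[ \partial h + h \partial = 1 + R, \qquad R = \Delta h + h \Delta . \]
By \eqref{eq:3}, $R$ is tame and lowers $\phi$ by at least 1. Hence
$R^{\mathbf a + 1} = 0$, and $(1+R)^{-1}$ is tame. It commutes with $\partial$,
because $\partial h + h \partial$ does. So $h(1+R)^{-1}$ is the required
contraction. $\qquad \Box$
\\[2mm]

We return to $G = W \rtimes \Omega$. Let $A$ be $\mc H$ or $\mc S$, with
completed tensor products in the second case. Let
$C_n(A) = A^{\otimes (n+1)}$ be its cyclic module. For
$\mathbf I = (I_0,\ldots,I_n) \in \mc P^{n+1}$, let $A_{\mathbf I}$ be the
quotient of $C_n(A)$ in which elements of $\mc H_{I_i}$ may be moved between the
$i$-th and the $(i+1)$-th factor. Indices are taken modulo $n+1$. The relations
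form the kernel of a continuous idempotent as in \eqref{eq:2}. Put
\[ Z_n(A) = C_*(\mc P^{n+1};\, \mathbf I \mapsto A_{\mathbf I}) . \]
These complexes form a cyclic object. The $i$-th face multiplies $a_i$ with
$a_{i+1}$ and omits $I_i$. The $i$-th degeneracy inserts $1$ after $a_i$ and
repeats $I_i$. The cyclic operator rotates both the $a_i$ and the $I_i$.

The homology of such an object is that of its total mixed complex. We will use
repeatedly that a morphism which is an isomorphism on $HH_*$ is also one on
$HC_*$ and $HP_*$, see \cite{Lod}. The summand for the vertex
$(\emptyset,\ldots,\emptyset)$ gives a morphism
$C_\bullet(A) \to Z_\bullet(A)$.

\begin{lem}\label{lem:13}
The morphism $C_\bullet(A) \to Z_\bullet(A)$ induces an isomorphism on $HH_*$.
\end{lem}
\emph{Proof.}
Consider the complexes of $A$-bimodules
\[ B_n = C_* \big( \mc P^{n+1};\, \mathbf I \mapsto A \otimes_{\mc H_{I_0}} A
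   \otimes_{\mc H_{I_1}} \cdots \otimes_{\mc H_{I_n}} A \big), \qquad
   B_{-1} = A . \]
The $i$-th face multiplies across the $i$-th tensor sign and omits $I_i$. The
map $x \mapsto 1 \otimes_{\mc H_\emptyset} x$ is an extra degeneracy. So the
total complex is a resolution of $A$, with a linear contraction that is
continuous for $A = \mc S$. Since the $\mc H_I$ are separable, its terms are
direct summands of free bimodules. The inclusion of the bar resolution is
therefore a homotopy equivalence of complexes of bimodules. Dividing by
commutators with $A$ gives the lemma. $\qquad \Box$
\\[2mm]

\emph{Proof of Theorem \ref{thm:3}.}
Fix $n$ and $\omega_0,\ldots,\omega_n \in \Omega$. The Coxeter group $W^{n+1}$
has the automorphism
\[ \theta(w_0,\ldots,w_n) =
   (\omega_1(w_1), \ldots, \omega_n(w_n), \omega_0(w_0)) . \]
Identify $(\omega_0 w_0,\ldots,\omega_n w_n) \in G^{n+1}$ with
$\theta \cdot (w_0,\ldots,w_n) \in W^{n+1}\theta$. Conjugation by
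$(u_i) \in W^{n+1}$ becomes $(g_i) \mapsto (u_{i-1} g_i u_i^{-1})$, and likewise
for the Hecke algebras. Thus
\begin{equation}\label{eq:5}
Z_n(\mc H) = \bigoplus\nolimits_{\omega_0,\ldots,\omega_n} Z(W^{n+1},\theta,q) .
\end{equation}
Only finitely many different automorphisms $\theta$ occur here.

The space $Z_n(\mc S)$ is the completion of \eqref{eq:5} for the $\ell^1$-norms
with weights $(1 + l(e) + \sum_i |\omega_i|)^k$. To see this, note that
$C_n(\mc S)$ is the analogous completion of $C_n(\mc H)$. By Lemma \ref{lem:8}
the quotient map $\pi$ to $\mc H_{\mathbf I}$-coinvariants is continuous for
these norms. So is a section $\iota$ that sends each $e_{\mc O}$ to some $N_w$
with $w \in \mc O_{\min}$. The identities $\pi p = \pi$ and $p = p \iota \pi$
persist after completion, so the extensions of $\pi$ and $p$ have the same
kernel.

Let $Z_n^{\min}$ be the sum of the subcomplexes $Z^{\min}$ in \eqref{eq:5}, and
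let $\hat Z_n^{\min}$ be its closure in $Z_n(\mc S)$. Tame operators extend to
the completion. So by Proposition \ref{prop:12} the inclusions
\[ Z_n^{\min} \to Z_n(\mc H) \qquad \text{and} \qquad
   \hat Z_n^{\min} \to Z_n(\mc S) \]
are quasi-isomorphisms for every $n$.

The function $m$ is constant on the conjugacy classes of $G$, because $\Omega$
preserves lengths. The minimal total length in the $W^{n+1}$-orbit of
$(g_0,\ldots,g_n)$ is $m(g_0 \cdots g_n)$. Indeed, this is a lower bound, and it
is attained by a tuple with $g_1,\ldots,g_n \in \Omega$. So the basis vectors of
$Z_n^{\min}$ are the classes, over the chains in $\mc P^{n+1}$, of the tensors
$N_{g_0} \otimes \cdots \otimes N_{g_n}$ with
\begin{equation}\label{eq:6}
l(g_0) + \cdots + l(g_n) = m(g_0 \cdots g_n) .
\end{equation}
Condition \eqref{eq:6} is preserved by rotation and by inserting $1$. It forces
$l(g_i g_{i+1}) = l(g_i) + l(g_{i+1})$, hence
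$N_{g_i} N_{g_{i+1}} = N_{g_i g_{i+1}}$, and it is preserved by this
multiplication too. Therefore $Z_\bullet^{\min}$ is a cyclic subobject, whose
structure maps in the basis $\{e\}$ do not depend on $q$. By \eqref{eq:3} the
same is true of its internal differential.

We obtain a commutative diagram of cyclic objects
\[ \begin{array}{ccccccccc}
C_\bullet(\mc H) & \to & Z_\bullet(\mc H) & \leftarrow & Z_\bullet^{\min} & \to &
Z_\bullet(\mh C[G]) & \leftarrow & C_\bullet(\mh C[G]) \\
\downarrow & & \downarrow & & \downarrow & & \downarrow & & \downarrow \\
C_\bullet(\mc S) & \to & Z_\bullet(\mc S) & \leftarrow & \hat Z_\bullet^{\min} &
\to & Z_\bullet(\mc S(G)) & \leftarrow & C_\bullet(\mc S(G))
\end{array} \]
By the above and Lemma \ref{lem:13}, all horizontal maps are isomorphisms on
$HH_*$, and hence on $HC_*$ and $HP_*$. If $l(g) = m(g)$, then $N_g$ and $g$ map
to the same basis vector of $Z_0^{\min}$. This gives the last statement.
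$\qquad \Box$
\\[2mm]

\emph{Proof of Theorem \ref{thm:2}.}
By Theorem \ref{thm:3} we may assume that $q=1$. What remains follows known
lines for group algebras, compare \cite{Bur,JOR,Eng}.

The group $G$ acts properly and cocompactly by isometries on the CAT(0) space
$X = \Sigma \times (\Omega \otimes \mh R)$. Fix $o \in X$. The orbit map
$g \mapsto go$ is a quasi-isometry. There are finitely many conjugacy classes of
elements of finite order. Every other element $g$ has an axis, and its
translation length $\|g\|$ is bounded below by a positive constant
\cite[II.2.8 and II.6.10]{BH}. According to the product $g = g_0 \cdots g_n$,
the cyclic module $\mh C[G^{n+1}]$ splits into finitely many summands $C_{[g]}$
with $g$ of finite order, and one summand $C_\infty$ for all $g$ of infinite
order. Its completion splits in the same way.

First we show that $C_\infty$ and its completion have no periodic cyclic
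homology. For $g$ of infinite order, let $\beta_g$ be the Busemann function of
the negative half of an axis. All axes are parallel, so $\beta_g$ is unique up
to a constant. It is 1-Lipschitz, and $\beta_g(gx) = \beta_g(x) + \|g\|$. To a
tuple with product $g$ we attach the numbers
\[ t_i = \frac{\beta_g(g_0 \cdots g_i \, o) -
   \beta_g(g_0 \cdots g_{i-1} \, o)}{\|g\|} . \]
They satisfy $\sum_i t_i = 1$ and $|t_i| = O(1+|g_i|)$. They add when two
neighbors are multiplied, they vanish on an inserted $1$, and they rotate with
the tuple. So $(g_i) \mapsto ((g_i,t_i))$ is a morphism of cyclic modules
\[ j : C_\infty \to C_\bullet(\mh C[G \times \mh R]) , \]
where $\mh R$ is discrete. The projection $G \times \mh R \to G$ induces a map
$\mr{pr}$ with $\mr{pr} \circ j = 1$ on $C_\infty$.

The derivation $\mc D(g,t) = t \cdot (g,t)$ of $\mh C[G \times \mh R]$ acts on
chains by $L_{\mc D} = \sum_i t_i$, so $L_{\mc D} \, j = j$. On the normalized
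complex we have the Cartan homotopy formula \cite[Proposition 4.1.8]{Lod}
\[ [b+B,\, e_{\mc D} + E_{\mc D}] = L_{\mc D} . \]
In each degree $e_{\mc D}$ and $E_{\mc D}$ are finite sums. Up to sign, every
term applies $\mc D$ to one entry, rotates the tuple, and either multiplies two
neighbors or inserts $1$. Hence $\mr{pr} \circ (e_{\mc D} + E_{\mc D}) \circ j$
contracts the periodic complex of $C_\infty$. By the bound on the $t_i$ it
extends to the completion.

Now let $g$ have finite order and put $\Gamma = Z_G(g)$. The map
\[ (x_0,\ldots,x_n) \mapsto
   (x_n^{-1} g x_0,\; x_0^{-1} x_1, \ldots,\; x_{n-1}^{-1} x_n) \]
identifies $\mh C[\Gamma \backslash G^{n+1}]$ with $C_{[g]}$ in degree $n$. The
$i$-th face omits $x_i$. The circumcenter of a $\langle g \rangle$-orbit lies in
the convex fixed point set $X^g$, so
\[ \tfrac12 d(x,gx) \leq d(x,X^g) \leq \mr{ord}(g) \, d(x,gx) . \]
Therefore the completion can be defined with the powers of the weight
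\[ \rho(x_0,\ldots,x_n) = 1 + \mr{diam} \{x_0 o,\ldots,x_n o\} + d(x_0 o,X^g) . \]

The group $\Gamma$ acts cocompactly on $X^g$, because $g$ has only finitely many
conjugates of any given length. Choose a $\Gamma$-equivariant retraction
$r : G \to \Gamma$ such that $r(x)o$ is at uniformly bounded distance from the
point of $X^g$ nearest to $xo$. It retracts the Hochschild complex of $C_{[g]}$
onto the bar complex $\mh C[\Gamma \backslash \Gamma^{\bullet+1}]$, with the
homotopy
\[ (x_0,\ldots,x_n) \mapsto \sum\nolimits_i (-1)^i
   (x_0,\ldots,x_i,r(x_i),\ldots,r(x_n)) . \]
In each degree both maps increase $\rho$ by at most a constant factor, so they
extend to the completions. On $\Gamma^{n+1}$ the weight $\rho$ is equivalent to
one plus the diameter in a word metric of $\Gamma$.

The geodesics of $X^g$ give $\Gamma$ a combing of linear growth. Meyer
\cite{Mey} proved that, for a group with a combing of polynomial growth, the
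functor $\mc S(\Gamma) \hat\otimes_{\mh C[\Gamma]} -$ turns the bar resolution of
$\mh C$ into a free bornological $\mc S(\Gamma)$-resolution of $\mh C$. That
resolution is then homotopy equivalent to the bar resolution over
$\mc S(\Gamma)$. Taking coinvariants, we see that the bar complex of $\Gamma$ is
quasi-isomorphic to its completion, via the inclusion.

So the inclusion of $C_{[g]}$ in its completion is an isomorphism on $HH_*$, and
hence on $HP_*$. Adding the finitely many classes $[g]$ and the vanishing
contribution of $C_\infty$, we conclude that
\[ HP_*(\mc H) \to HP_*(\mc S) \]
is an isomorphism. $\qquad \Box$

\end{document}
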